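# The arithmetic threshold for dispersion of the almost Mathieu operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the almost Mathieu operator with coupling $\lambda>0$ and irrational frequency $\alpha$. If $\lambda<e^{-2\beta(\alpha)}$, we prove that the $\ell^1\to\ell^\infty$ norm of its propagator is $t^{-1/3}$ up to logarithmic factors, from above and below. If $\lambda>e^{-2\beta(\alpha)}$, it satisfies no power-law decay bound. We also show that $|\log\lambda|=2\beta(\alpha)$ is the threshold for Hölder continuity of the integrated density of states. The two-sided dispersive estimate holds for all subcritical analytic potentials with Diophantine frequency.

## 1. Introduction

Let $V$ be real-analytic on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, let $(1,\alpha)$ be rationally independent, and set
$$(H_\theta u)_n=u_{n+1}+u_{n-1}+V(\theta+n\alpha)u_n,\qquad D(t)=\|e^{-itH_\theta}\|_{\ell^1(\mathbb Z)\to\ell^\infty(\mathbb Z)}.$$
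By covariance, continuity and density of orbits, $D(t)$ equals $\sup_{\theta,\,n\ge0}|e^{-itH_\theta}(0,n)|$. In particular it does not depend on $\theta$.

The almost Mathieu operator is the case $d=1$, $V=2\lambda\cos2\pi\theta$, $\lambda>0$. Let $q_n$ be the continued fraction denominators of $\alpha$, and let
$$\beta=\beta(\alpha)=\limsup_n q_n^{-1}\log q_{n+1}\in[0,\infty].$$
For $\lambda<1$ the spectrum is purely absolutely continuous for every irrational $\alpha$ [A1]. We determine when the evolution disperses, and at what rate.

### Previous results

- For periodic operators, $D(t)\le Ct^{-1/3}$ (Damanik–Fillman–Young [DFY]). For Pastur–Tkachenko limit-periodic operators, $D(t)\le C_\varepsilon t^{-1/3+\varepsilon}$ (Black–Damanik–Fillman–Young [BDFY]).
- For quasi-periodic operators, the best bound I know is due to Bambusi and Zhao [BZ]: $D(t)\le Ct^{-1/3}e^{C(\log\log t)^2}$. It requires $\alpha$ Diophantine and $V$ small depending on $\alpha$.
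- For subcritical $V$ and Diophantine $\alpha$, Wang and Zhou [WZ] proved that the *diagonal* entries of $e^{-itH}$ are $O(t^{-1/2})$. This does not bound $D(t)$.
- The almost Mathieu integrated density of states (IDS) is not Hölder continuous if $|\log\lambda|<\frac23\beta$ (Avila–Last–Shamis–Zhou [ALSZ]). This excludes power decay in that range [WZ]. The IDS is Hölder continuous if $|\log\lambda|>4\beta$ (Han–Schlag [HS]).
- The almost Mathieu gaps decay exponentially if $\beta=0$ and $\lambda\ne1$ [LYZZ], or if $|\log\lambda|>C\beta$ for a large constant $C$ [LS].

### New results

**Theorem 1.** Consider the almost Mathieu operator with any irrational $\alpha$.

(a) If $\lambda<e^{-2\beta}$, then for all large $t$,
$$t^{-1/3}(\log t)^{-C}\le D(t)\le Ct^{-1/3}(\log t)^4 .$$

(b) If $\lambda>e^{-2\beta}$, then $\limsup_{t\to\infty}(\log t)^CD(t)=\infty$ for some $C$.

Since $\beta=0$ for almost every $\alpha$, part (a) then covers the whole range $\lambda<1$.

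**Theorem 2.** Consider the same operator.

(a) If $|\log\lambda|>2\beta$, the gap with label $\ell\neq0$ has length at most $Ce^{-c|\ell|}$, and the IDS is Hölder continuous with every exponent below $1/2$.

(b) If $|\log\lambda|<2\beta$, the IDS is not Hölder continuous.

**Theorem 3.** Let $\alpha$ be Diophantine. Suppose that either $d=1$ and every energy in the spectrum is subcritical in the sense of [A2], or $d\geq1$ and $V$ is sufficiently small in an analytic norm, depending on $\alpha$. Then for all large $t$,
$$t^{-1/3}(\log t)^{-C}\le D(t)\le t^{-1/3}(\log t)^{C}.$$

I do not treat the borderline $\lambda=e^{-2\beta}$, which includes $\lambda=1$, $\beta=0$. I do not claim that the logarithmic factors are optimal.

### Method

The key idea comes from [BDFY]. When the density of states is an equilibrium measure, potential theory makes its density convex on each band, however many gaps there are (see also [BDT]). This convexity supplies the third-derivative bound in van der Corput's lemma.

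In [BDFY] the idea is applied to periodic approximants, which are too coarse here. We instead ignore the gaps shorter than $t^{-20}$ and prove a convexity inequality $\rho''\ge c\rho^4$ on the resulting bands. This gives a general criterion for dispersion (§§3–4).

Sections 5–6 verify the criterion for $\lambda<e^{-2\beta}$. They use Lagrange interpolation as in [J, AJ1] and zero counting in the spirit of [GS]. The same threshold occurs for localization at completely resonant phases [L]. Section 7 sharpens the band-edge mechanism of [ALSZ] by adding a first-order adiabatic correction.

## 2. Preliminaries

Standard facts used without citation can be found in [DF]. Constants never depend on $\theta$ or $t$, and $\|x\|=\operatorname{dist}(x,\mathbb Z)$ for real $x$.

Let $\Sigma$ be the spectrum, $\nu$ the density of states measure, and $G(i,j;z)$ the kernel of $(H_\theta-z)^{-1}$. Put
$$L(z)=\int\log|z-x|\,d\nu(x)\ge0,\qquad m(z)=\int\frac{d\nu(x)}{x-z}=\int G(0,0;z)\,d\theta .$$
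Thus $L$ is the Lyapunov exponent. Write $d_\Sigma(z)=\min(1,\operatorname{dist}(z,\Sigma))$.

A *gap* is a component of $\mathbb R\setminus\Sigma$, possibly unbounded. On a gap the IDS equals $\ell\cdot\alpha$ mod 1, where $\ell\in\mathbb Z^d$ is its *label*. Distinct gaps have distinct labels unless both are unbounded.

For $\operatorname{Im}z>0$, normalize the Weyl solutions $\psi_\pm$ so that $G(i,j)=\psi_-(i)\psi_+(j)$ for $i\le j$. The determinant on the sites strictly between $a$ and $b$ is
$$P(a,b):=\det(z-H|_{(a,b)})=\psi_-(a)\psi_+(b)-\psi_+(a)\psi_-(b).$$
Hence, for all $z\notin\Sigma$,
$$G(i,j)\,[G(a,b)-P(a,b)]=G(i,a)\,G(b,j)\qquad(i\le a<b\le j).\tag{1}$$
Since $P$ has real zeros, $|P(a,b;E+i\eta)|\ge|P(a,b;E)|$.

A Herglotz function $f$ satisfies
$$\log f(z)=\log|f(i)|+\int\Big(\frac1{y-z}-\frac y{1+y^2}\Big)\xi_f(y)\,dy,\qquad \xi_f(y)=\frac{\arg f(y+i0)}\pi.\tag{2}$$
Moreover, $\log|f|$ is the Poisson integral of its boundary values, and so is $L$. If $k$ is holomorphic in the upper half-plane with $\operatorname{Im}k=L$, then for $z=E+i\eta$,
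$$k'(z)=\frac1\pi\int\frac{L(y)\,dy}{(y-z)^2},\qquad \operatorname{Im}m(z)=\operatorname{Re}k'(z)\le\frac1\pi\int\frac{L(y)\,dy}{|y-z|^2}=\frac{L(z)}\eta.\tag{3}$$

For the rest of this section suppose that $L=0$ on $\Sigma$.

By Kotani theory, for a.e. $\theta$ and a.e. $y\in\Sigma$, the boundary values of $\psi_\pm/\psi_\pm(0)$ are linearly independent and complex conjugate. At such $y+i0$,
$$\xi_{G(j,j)}=\tfrac12,\qquad|G(0,n)|^2=|G(0,0)G(n,n)|.\tag{4}$$
Also $\xi_m=\frac12$ a.e. on $\Sigma$. Indeed, where $m$ has a nontangential limit,
$$0\le L(y+(s+i)\varepsilon)=\varepsilon(\operatorname{Im}m-s\operatorname{Re}m)+o(\varepsilon)$$
for every real $s$, which forces $\operatorname{Re}m=0$.

Finally, let $(a,b)$ be disjoint from $\Sigma$, and let $U$ be its union with the two unbounded gaps. For $a,b,z$ in a fixed bounded set,
$$\int_U\frac{L(y)\,dy}{|y-z|^2}\ge c\Big(1+\frac{b-a}{s}\Big)^{1/2},\qquad s=\operatorname{dist}(z,\{a,b\}).\tag{5}$$
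To see this, note that $(z-a)(z-b)$ maps $\Sigma$ into a fixed interval $[0,C]$. Let $g$ be the Green function of that interval. The maximum principle gives $L(z)\ge\frac12g((z-a)(z-b))$, so $L(y)\ge c\sqrt{(y-a)(b-y)}$ on $(a,b)$. If $s\le(b-a)/2$, integrate over the points within $s$ of the nearest endpoint. Otherwise the unbounded gaps suffice.

## 3. A criterion for dispersion

**Proposition 4.** Assume the following.

- **(H1)** $L=0$ on $\Sigma$, and $\nu(I)\le C|I|^{1/3}$ for all intervals $I$.
- **(H2)** The gap with label $\ell\ne0$ has length at most $Ce^{-c|\ell|}$.
- **(H3)** For some $\vartheta\ge0$, all $\theta$, all $0<\eta\le\frac12$, and all $E$ in the convex hull of $\Sigma$,
$$\eta\operatorname{Im}G(0,0;E+i\eta)\le C(\log1/\eta)^\vartheta L(E+i\eta).$$
- **(H4)** $\|\ell\cdot\alpha\|\ge e^{-C|\ell|}$ for $\ell\ne0$.

Then $t^{-1/3}(\log t)^{-C}\le D(t)\le Ct^{-1/3}(\log t)^{\vartheta+d+2}$ for large $t$.

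We first record three consequences of the hypotheses. If $E\in\Sigma$ is nearest to $z$, then (H1) gives
$$L(z)\le\int\log\Big(1+\frac{|z-E|}{|E-x|}\Big)d\nu(x)\le C\operatorname{dist}(z,\Sigma)^{1/3}.\tag{6}$$
By (H2), summing over gaps $\Gamma$,
$$\sum_{|\Gamma|<s}|\Gamma|^a\le C_as^a(\log1/s)^d\qquad(a>0,\ s\le\tfrac12).\tag{7}$$
The third consequence uses only (H2) and (H4).

> **(S)** For each $a>0$ there is $K$ such that, for small $r$, an interval of $\nu$-mass at most $2r^a$ meets at most $K$ gaps of length at least $r^{100}$.

Indeed, the labels of these gaps have size $O(\log1/r)$ and mutual distances at least $c\log1/r$.

### 3.1. Polynomial bounds

**Lemma 5.** For all $\theta$, $n\ge1$ and $z\notin\Sigma$,
$$|P(0,n;z)|\le Cn^Ce^{nL(z)},\qquad|G(0,n;z)|\le Cn^3d_\Sigma(z)^{-1}e^{-nL(z)}.$$

*Proof.* The second bound follows from (6) when $\operatorname{dist}(z,\Sigma)\le n^{-3}$. Elsewhere it follows from the maximum principle for $\log|G(0,n)|+nL$, which tends to $-\infty$ at infinity.

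By the maximum principle again, it remains to prove $M:=\max_\theta|P(0,n;E)|\le Cn^C$ for $E\in\Sigma$. Assume $M\ge1$. On a fixed complex neighborhood of $\mathbb T^d$ we have $|P|\le C^n$. The three-lines theorem and Cauchy's estimate give $|\nabla_\theta P|\le CnM$. Thus $|P|\ge M/2$ on a ball of radius $c/n$.

Let $z=E+i\eta$. The Herglotz functions $m_j=-\psi_+(j)/\psi_+(j-1)$ satisfy
$$\operatorname{Im}m_j=|m_j|^2(\eta+\operatorname{Im}m_{j+1}),\qquad c\eta\le\operatorname{Im}m_j\le\eta^{-1},\qquad\int\log|m_j|\,d\theta=-L(z).$$
Put $S=\sum_{j=1}^n\log(1+\eta/\operatorname{Im}m_{j+1})\ge0$. Then
$$\Big|\frac{G(0,0)}{G(0,n)}\Big|^2=e^S\,\frac{\operatorname{Im}m_{n+1}}{\operatorname{Im}m_1},\qquad\int S\,d\theta=2nL(z)\le Cn\eta^{1/3}.$$
Take $\eta=c'n^{-3(d+1)}$ with $c'$ small. Then $S\le1$ at some point of the ball. There, (1) with $i=a=0$ and $j=b=n$ gives $M/2\le|P(0,n;z)|\le C\eta^{-2}$. ∎

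### 3.2. Convexity

Fix a large $t$, and put $T=\log t$ and $\eta=t^{-6}$. Call a gap *large* if its length is at least $t^{-20}$, and let $\Omega$ be the union of the large gaps. The components of $\mathbb R\setminus\Omega$ are called *bands*; there are at most $CT^d$ of them. Set
$$\delta(E)=\operatorname{dist}(E,\Omega),\qquad X=\{\delta\ge1/t\},\qquad\rho(E)=\frac1\pi\int_\Omega\frac{L(y)\,dy}{(y-E)^2}.$$
On each band let $\kappa$ be a real primitive of $\rho$.

**Lemma 6.** In the interior of each band,
$$c\le\rho\le C\delta^{-2/3},\qquad|\rho'|\le2\rho/\delta,\qquad\rho''\ge c\rho^4 .$$
For every interval $I\subset X$ and every real $N$,
$$\Big|\int_I\rho(E)\,e^{i(N\kappa(E)-tE)}\,dE\Big|\le Ct^{-1/3}.\tag{8}$$

*Proof.* By (6), $L(y)\le C|y-E|^{1/3}$ for $y\in\Omega$, since a band endpoint lies between $y$ and $E$. This gives the upper bound for $\rho$. The lower bound comes from the unbounded gaps, and the bound for $\rho'$ follows by differentiation.

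Since $\rho''=\frac6\pi\int_\Omega L(y)(y-E)^{-4}dy$, splitting the integral for $\rho$ at $|y-E|=r$ gives
$$\rho\le r^2\rho''/6+Cr^{-2/3}.$$
Choosing $r=(2C/\rho)^{3/2}$ yields $\rho''\ge c\rho^4$.

By convexity, $I$ splits into at most six intervals on which $\rho$ is monotone and either $|N\rho-t|\ge t/2$ or $|N\rho-t|<t/2$ throughout.

In the first case, $\rho/(N\rho-t)$ is monotone and bounded by $2\rho/t\le Ct^{-1/3}$. Integration by parts proves (8).

In the second case, $\rho\asymp t/N$, and the phase has third derivative $N\rho''\ge ct(t/N)^3$. Van der Corput's lemma gives the bound $C(t/N)\,[t(t/N)^3]^{-1/3}=Ct^{-1/3}$. ∎

### 3.3. The resolvent on the bands

The exponential series shows that, for a suitable $C_1$,
$$|e^{-itH}(0,n)|\le e^{-|n|}\qquad(|n|>C_1t).\tag{9}$$

**Lemma 7.** For a.e. $\theta$, all $0\le n\le C_1t$ and all $E\in X$,
$$G(0,n;E+i\eta)=u(E)\rho(E)e^{in\kappa(E)},\qquad|u|\le CT^\vartheta,\qquad|u'|\le CT^{\vartheta+1}/\delta .$$

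*Proof.* Put $A=G(0,n)e^{-ink}$ and $R=A^2/(G(0,0)G(n,n))$. Since $G(0,n)=\pm G(0,0)m_1\cdots m_n$, the function $\log|R|$ is the Poisson integral of its boundary values $r(y)$. By (4), $r=0$ a.e. on $\Sigma$.

If $n=0$, then $r=0$ everywhere. Otherwise, (1) gives $G(0,0)G(n,n)/G(0,n)=G(0,n)-P(0,n)$. So Lemma 5 bounds both $r$ and $-r$ on the gaps:
$$|r(y)|\le C\log\frac{t}{d_\Sigma(y)}-\log|G(0,0;y)G(n,n;y)|.$$
On a bounded gap, $G(j,j;y)$ increases with slope at least $c$. Hence $|G(j,j;y)|\ge c|y-y'|$ for some $y'$ in the closure of the gap. On an unbounded gap, $|G(j,j;y)|\ge c/(1+|y|)$. So the closure of each gap contains points $y_1,\dots,y_4$ such that, on this gap,
$$|r(y)|\le CT+C\sum_{i=1}^4\big|\log|y-y_i|\big|.$$

Consider the small gaps together with the $t^{-20}$-neighborhoods of the $y_i$ in the large gaps. By (7), the integral of $1+|r|$ over this set is at most $t^{-19}$. On the rest of $\Omega$, $|r|\le CT+C\log^+|y|$. For $z=E+i\eta$ with $E\in X$ we therefore have
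$$\int_{\mathbb R\setminus\Sigma}\frac{1+|r(y)|}{|y-z|^2}\,dy\le\frac{CT}{\delta(E)}.\tag{10}$$

By (2) and (4),
$$2\frac{A'(z)}{A(z)}=\int_{\mathbb R\setminus\Sigma}\Big(\xi_{G(0,0)}+\xi_{G(n,n)}-1+\frac r{\pi i}\Big)\frac{dy}{(y-z)^2}.$$
Thus $|A'/A|\le CT/\delta$. The Poisson formula and (10) also show that $\log|R(z)|$ and $\arg G(j,j;z)-\pi/2$ are $O(\eta tT)$.

By (3) and (7),
$$|k'(z)-\rho(E)|\le Ct^{-4},\qquad L(z)/\eta\le2\rho(E).\tag{11}$$
Using (H3), we get $|A(z)|\le C\sup_j\operatorname{Im}G(j,j;z)\le CT^\vartheta\rho(E)$.

Set $u=Ae^{in(k-\kappa)}/\rho$. Since $|e^{ink}|\le1$ and $u'/u=A'/A+in(k'-\rho)-\rho'/\rho$, both bounds follow. ∎

### 3.4. The upper bound

By (9) and continuity in $\theta$, it suffices to consider $\theta$ and $n$ as in Lemma 7. The spectral theorem gives
$$e^{-t\eta}e^{-itH}(0,n)=\frac1\pi\int e^{-itE}\operatorname{Im}G(0,n;E+i\eta)\,dE.$$

On each component of $X$, the function $u$ has supremum and total variation at most $CT^{\vartheta+2}$. Apply (8) with $N=\pm n$ and integrate by parts. The contribution of $X$ is at most $CT^{\vartheta+d+2}t^{-1/3}$.

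Outside $X$, use $2|\operatorname{Im}G(0,n)|\le\operatorname{Im}G(0,0)+\operatorname{Im}G(n,n)$. If $\mu_j$ is the spectral measure at site $j$, then
$$\int_{\mathbb R\setminus X}\operatorname{Im}G(j,j;E+i\eta)\,dE\le\pi\mu_j\{\delta\le2/t\}+C\eta t.$$
The set $\Sigma\cap\{\delta\le2/t\}$ is covered by $CT^d$ intervals of radius $2/t$ centered at band endpoints. By (H3) and (6), each has $\mu_j$-mass at most $CT^\vartheta t^{-1/3}$. This proves the upper bound in Proposition 4.

## 4. The lower bound, and Theorem 3

We keep the notation of §3.2.

**Lemma 8.** There are $\rho_*\asymp1$ and an interval $I\subset X$ such that
$$T^{-C}t^{-1/3}\le|I|\le t^{-1/3},\qquad0\le\rho-\rho_*\le T^Ct^{-2/3}\ \text{ on }I.$$

*Proof.* Some band has $\nu$-mass at least $cT^{-d}$, hence length at least $cT^{-3d}$. By (7), $|\Sigma|>0$. Fix a point of $\Sigma$ where $m$ has a finite boundary value. At that point $\rho\le C$ for every $t$, by (3).

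By (5), $\rho\to\infty$ at band edges. So $\rho$ attains a global minimum $\rho_*\asymp1$ at some $E_*$. Again by (5), every large gap satisfies
$$\min(1,|\Gamma|)\le C\operatorname{dist}(E_*,\Gamma).\tag{12}$$

Call a small dyadic number $r$ *clean* if no large gap of length at least $r^{30}$ meets
$$\mathcal A_r=\{y:\ r/4\le|y-E_*|\le4r\}.$$
By (S) and (12), the number of unclean scales in $[r^2,r]$ is bounded. Thus runs of consecutive unclean scales have bounded length, and there are $O(\log T)$ such runs above $1/t$.

Write $s=y-E_*$ and $Q(r)=\frac1\pi\int_{\Omega\cap\{|s|>r\}}Ls^{-4}\,dy$, so that $c\le Q(r)\le Cr^{-3}$.

Let $r$ be clean. Consider those $h\in[r,2r]$ for which $E_*\pm h$ are at distance at least $|\Gamma|^{1/3}$ from each large gap $\Gamma$ meeting $\mathcal A_r$. By (7), they form a set of measure at least $r/2$. The kernel
$$\frac1{2(s-h)^2}+\frac1{2(s+h)^2}-\frac1{s^2}$$
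is at most $-1/(4s^2)$ for $|s|\le h/2$, and at most $6h^2/s^4$ for $|s|\ge2h$. Its integral against $L$ over $\Omega\cap\mathcal A_r$ is at most $C\sum|\Gamma|^{1/3}\le r^9$. Therefore
$$\Big[\frac{\rho(E_*+h)+\rho(E_*-h)}2-\rho_*\Big]+\frac1{4\pi}\int_{\Omega\cap\{|s|<r/4\}}\frac{L\,dy}{s^2}\le Cr^2Q(r).\tag{13}$$

Both terms on the left are nonnegative. Also $\mathcal A_r$ contributes at most $r$ to the integral defining $Q$. Hence, for clean $r$,
$$Q(r/2)\le(1+Cr)Q(r),\qquad Q(r')\le C(r/r')^2Q(r)\quad(r'<r).$$
Start from a clean scale of order one and descend. Each unclean run costs a bounded factor, so $Q(r)\le T^C$ for $r\ge1/t$.

Now take a clean $r\asymp t^{-1/3}$. By (13), $\rho\le\rho_*+T^Ct^{-2/3}$ on a set of measure at least $r/2$. By convexity, this sublevel set meets each band in an interval. One of these intervals contains the required $I$. ∎

*Proof of the lower bound in Proposition 4.* Consider the contraction
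$$F=\frac1\pi\int_Ie^{-itE}\operatorname{Im}(H_\theta-E-i\eta)^{-1}\,dE.$$
For a.e. $\theta$ and $|n|\le C_1t$, Lemma 7 and covariance give $|F(0,n)|\le T^Ct^{-1/3}$.

Put $x_n=\big||n|\rho_*-t\big|$. If $x_n\ge T^Ct^{1/3}$, the phase derivatives $\pm|n|\rho-t$ have modulus at least $x_n/2$ on $I$. Each has at most two intervals of monotonicity. Integration by parts then gives $|F(0,n)|\le T^C/x_n$. Summing these bounds,
$$\sum_{|n|\le C_1t}|F(0,n)|\le T^C.$$
With (9), this gives $|\langle e^{-itH}\delta_0,F\delta_0\rangle|\le T^CD(t)+e^{-ct}$.

On the other hand, the spectral theorem gives
$$\langle e^{-itH}\delta_0,F\delta_0\rangle=\frac1\pi\int_I\operatorname{Im}G(0,0;E+i\eta)\,dE+O(t\eta T).$$
By (3) and (11), the $\theta$-average of the main term is at least $c|I|$. Thus $D(t)\ge T^{-C}t^{-1/3}$. ∎

*Proof of Theorem 3.* Hypothesis (H4) is immediate. Hypothesis (H2) is proved in [LYZZ, Theorems 1.2 and 1.4]. Moreover, $L=0$ on $\Sigma$ and the IDS is $\frac12$-Hölder. For small $V$ this is in [HA], and for subcritical $V$ it follows from [AJ2, A3]; see also [WZ, Theorem 1.1]. So (H1) holds.

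It remains to prove (H3). By continuity it suffices to treat a.e. $\theta$, and we may take $\eta$ small. Let $z=E+i\eta$ and $\Lambda=\log1/\eta$. Truncate the two unbounded gaps to length one. By (2) and (4),
$$\log|G(0,0;z)|=\int_{\text{gaps}}\big(\xi_{G(0,0)}-\tfrac12\big)\operatorname{Re}\frac1{y-z}\,dy+O(1).$$

Gaps shorter than $\eta^3$ contribute $O(1)$ by (7). The others have labels $O(\Lambda)$. By (H1) and the Diophantine condition, they are mutually $\Lambda^{-C}$-separated. Thus all of them except the nearest one, $(a,b)$, contribute $O(\log\Lambda)$ in total.

By monotonicity of $G(0,0)$ on $(a,b)$, that gap contributes
$$\log\frac{|z-y_0|}{|(z-a)(z-b)|^{1/2}}$$
for some $y_0\in[a,b]$. Hence, by (5) and (3),
$$|G(0,0;z)|\le\Lambda^C\Big(1+\frac{b-a}{\operatorname{dist}(z,\{a,b\})}\Big)^{1/2}\le C\Lambda^C\,\frac{L(z)}\eta .$$
Proposition 4 now applies. ∎

## 5. The dual operator below the threshold

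In §§5–6, $H$ is the almost Mathieu operator with $\gamma:=-\log\lambda>2\beta$. In particular (H4) holds. The Aubry dual
$$(\hat H_xu)_n=\lambda(u_{n+1}+u_{n-1})+2\cos2\pi(x+n\alpha)\,u_n$$
has the same $\Sigma$ and $\nu$. Let $\hat G_x$ be its resolvent kernel. The duality unitary identifies the Fourier coefficients of $G(0,0)$:
$$\int e^{2\pi ij\theta}G(0,0;z)\,d\theta=\int\hat G_x(j,0;z)\,dx.\tag{14}$$

**Lemma 9.** For all $x\in\mathbb T$ and $z\notin\Sigma$,
$$|\hat G_x(i,j;z)|\le C\,d_\Sigma(z)^{-2}e^{-c|i-j|}.$$

*Proof.* We show that every block of $R\ge R_0$ consecutive sites contains a subblock $B$ with
$$|\det(\lambda^{-1}(z-\hat H_x)|_B)|\ge e^{cR},\tag{15}$$
uniformly in $x$ and $z$. If $e^{cR}\ge2/d_\Sigma(z)$, the lemma then follows from (1), applied to $\lambda^{-1}\hat H_x$ and the block between $i$ and $j$. Otherwise the trivial resolvent bound suffices.

*Choice of scale.* Fix a small $\varepsilon>0$. For an integer $k$, let $q$ be the largest denominator $q_n\le\varepsilon k$, let $q^+$ be the next one, and let $\sigma=\min_{0<l\le5k}\|l\alpha\|$.

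Put $k_1=\lfloor R/10\rfloor$. If no denominator lies in $(\varepsilon k_1,5k_1]$, take $k=k_1$; then $\sigma\ge1/(2q^+)$. Otherwise take $k=\lfloor\varepsilon k_1/5\rfloor$; then $\sigma\ge1/(10k_1)\ge c_\varepsilon/q^+$. In both cases, for large $R$,
$$\sigma\ge e^{-(\beta+\varepsilon)q}.$$

*Interpolation.* The determinant in (15) on a block of length $k$ is an even trigonometric polynomial of the phase $y$ at the midpoint of the block. It therefore equals $f(2\cos2\pi y)$, where $f$ has degree $k$ and leading coefficient of modulus $e^{\gamma k}$.

Take $2k+2$ consecutive translates of such a block inside the given block, with midpoint phases $y_j=y+j\alpha$, $0\le j\le2k+1$. At most one $l\in[0,4k+2]$ satisfies $\|2y+l\alpha\|<\sigma/2$. So one of the index sets $\{0,\dots,k\}$ and $\{k+1,\dots,2k+1\}$ has $\|2y+(i+j)\alpha\|\ge\sigma/2$ for all its pairs $i,j$.

Write $s(v)=|2\sin\pi v|$. Lagrange interpolation on this index set gives
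$$e^{\gamma k}\le\sum_j\frac{|f(2\cos2\pi y_j)|}{\prod_{i\ne j}s((i-j)\alpha)\ \prod_{i\ne j}s(2y+(i+j)\alpha)}.$$
Every factor in the denominators is at least $\sigma$.

By [AJ1, Lemma 9.7], the product of $s(v+i\alpha)$ over $q$ consecutive values of $i$, with the smallest factor omitted, is at least $q^{-C}$. Split each of our two products into groups of length $q$. This requires inserting at most $q+1$ missing factors, each at most 2. So each product is at least
$$2^{-q-1}(\sigma q^{-C})^{k/q+1}\ge e^{-(\beta+C'\varepsilon)k}.$$
Thus one of the determinants has modulus at least $e^{(\gamma-2\beta-2C'\varepsilon)k}/(k+1)$. Since $\gamma>2\beta$, this proves (15) for small $\varepsilon$. ∎

**Lemma 10.** Hypothesis (H2) holds, and (H3) holds with $\vartheta=1$.

*Proof.* The positive function $\theta\mapsto\operatorname{Im}G(0,0;E+i\eta)$ has mean $\operatorname{Im}m\ge c\eta$. By (14) and Lemma 9, its $j$th Fourier coefficient is bounded by $\min(\operatorname{Im}m,\,C\eta^{-2}e^{-c|j|})$. Its supremum is therefore at most $C\log(1/\eta)\operatorname{Im}m$. With (3), this gives (H3).

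Next consider a bounded gap of length $g$ and label $\ell$. Since $m'\ge c$ there, it contains a point $E$ with $\operatorname{dist}(E,\Sigma)\ge g/4$ and $|m(E)|\ge cg$.

The function $\theta\mapsto G(0,0;E)$ is holomorphic and bounded by $Cg^{-2}$ in a fixed strip. Its modulus is at least $cg$ somewhere on $\mathbb T$. By Jensen's formula it has at most $C\log(C/g)$ zeros on $\mathbb T$.

By the rotation-number form of gap labelling, the stable direction $\theta\mapsto[\psi_+(1):\psi_+(0)]\in\mathbb{RP}^1$ is continuous and has degree $\pm\ell$. So $\psi_+(0)$, and hence $G(0,0;E)$, vanishes at no fewer than $|\ell|$ phases. Thus $|\ell|\le C\log(C/g)$. ∎

## 6. Hölder continuity

The main step is to exclude a very thin piece of spectrum between two wide gaps. In this section $\eta>0$ is a small parameter and $\Lambda=\log1/\eta$.

**Lemma 11.** For each $a>0$ there is $N$ such that the following holds for small $\eta$. Suppose two distinct gaps have lengths at least $g$, where $\eta^{10}\le g\le1$. Suppose the part $\Sigma_0$ of the spectrum between them has mass $\mu=\nu(\Sigma_0)\le2\eta^a$. Then the gaps are at distance at least $g\Lambda^{-N}$.

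*Proof.* Suppose not, and put $w=g\Lambda^{-N}\ge\eta^{11}$. We construct a rational function that falls off faster than its local degree allows. The constants below are independent of $N$, provided $\eta$ is small.

Both labels are $O(\Lambda)$, so $\mu\ge\eta^C$ by (H4). Fix $E\in\Sigma_0$ and $z=E+iw$. Let $\Pi_x$ be the spectral projection of $\hat H_x$ onto $\Sigma_0$, and put
$$p(x)=\Pi_x(0,0),\qquad f(x)=w\operatorname{Im}\hat G_x(0,0;z).$$
Then $\int p=\mu$ and $p/2\le f\le p+\Lambda^{-2N}$.

*Step 1: concentration of $p$.* Integrating the resolvent over $|\zeta-E|=g/2$ and using Lemma 9 gives $|\Pi_x(0,j)|\le Cg^{-1}e^{-c|j|}$. Take $R=\lceil C_0\Lambda\rceil$ with $C_0$ large. Since $p(x)=\sum_j|\Pi_x(0,j)|^2$ and $|\Pi_x(0,j)|^2\le p(x)p(x+j\alpha)$,
$$p(x)\le p(x)\sum_{|j|\le R}p(x+j\alpha)+\tfrac12\min(\mu,\eta).$$
Integration gives $\int p^2\ge\mu/(6R)$. Also, the sum is at least $\frac12$ wherever $p>\eta$. Using $p\le1$ and Markov's inequality, we obtain
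$$|\{p>1/(12R)\}|\ge\frac\mu{12R},\qquad|\{p>\eta\}|\le6R\mu.\tag{16}$$

*Step 2: rational approximation.* By (H4), we can choose an integer $S\asymp\Lambda$ with $S\le R$ and $\|j\alpha\|\ge\eta^{a/2}$ for $0<j<S$. Using the resolvents of finite blocks, define
$$f_0(x)=w\operatorname{Im}\hat G_x^{[-R,R]}(0,0;z),\qquad F(x)=w\sum_{j=0}^{S-1}\operatorname{Im}\hat G_x^{[-R,R+S]}(j,j;z).$$
By Lemma 9 and the resolvent identity, $|f_0-f|\le\eta$, and the $j$th term of $F$ is within $\eta$ of $f(x+j\alpha)$. By Cramer's rule, $f_0$ and $F$ are ratios of trigonometric polynomials of degree $O(R)$. For $F$ this holds because all its terms use the same block.

The set $\{f_0>1/(30R)\}$ has $O(R)$ components. By (16), it contains an interval $J$ of length $c\mu/R^2$. Hence
$$F\ge\frac1{40R}\quad\text{on each of the intervals }J_j=J-j\alpha,\ \ 0\le j<S.$$
By (16) again, $F\le2R\Lambda^{-2N}$ outside a set $Y$ of measure at most $6R^2\mu$.

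*Step 3: zero counting.* The discs in $\mathbb C/\mathbb Z$ of radius $\eta^{a/2}/2$ about the midpoints of the $J_j$ are disjoint. Since $R/S=O(1)$, one of them contains at most $n_0$ zeros and poles of $F$. Here $n_0\geq1$ is a constant independent of $N$. Fix this $j$.

Choose $x_1\in J_j$, and choose $x_2\notin Y$ in the concentric interval of length $12R^2\mu$. We may take both at distance at least $|J|/(10n_0)$ from those zeros and poles.

Factor $F$ as a rational function of $e^{2\pi ix}$. Between $x_1$ and $x_2$, each factor coming from the disc changes in modulus by a ratio at most $CR^4$. Each of the other $O(R)$ factors changes by a ratio $1+O(R^2\eta^{a/2})$. Therefore
$$c\Lambda^{2N-2}\le F(x_1)/F(x_2)\le C\Lambda^{4n_0}.$$
For $N=2n_0+2$ and small $\eta$ this is a contradiction. ∎

**Proposition 12.** The IDS is Hölder continuous with every exponent below $1/2$.

*Proof.* Let $\omega(\eta)=\sup_{E\in\Sigma}\eta|m(E+i\eta)|$. Then $\nu([E-\eta,E+\eta])\le2\omega(\eta)$ for $E\in\Sigma$.

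*Initial scale.* The dual Lyapunov exponent is $L+\gamma\ge\gamma>0$. Hence [BJ, Proposition 9 and the display following it] gives, for every large denominator $q$ and all bounded real $E,E'$,
$$|L(E)-L(E')|\le C^q|E-E'|+2e^{-cq}.$$
Thus $L\le3e^{-cq}$ at real points within $s_0=C^{-q}e^{-cq}$ of $\Sigma$. With $s=s_0^2$, the Poisson formula gives $L(E+is)\le Ce^{-cq}$ for $E\in\Sigma$. So
$$\nu([E-s,E+s])\le C\,[L(E+is)-L(E)]\le Ce^{-cq}.$$
Splitting the integral defining $m$ at distance $s$ gives $\omega(s^2)\le Ce^{-cq}+s$. Hence there is $a\in(0,\frac14)$ such that $\omega(\eta)\le\eta^a$ for some arbitrarily small values of $\eta$.

*Inductive step.* Suppose $\omega(\eta)\le\eta^a$ with $\eta$ small. Let $E\in\Sigma$ and $\eta^2\le\eta'\le\eta$. Since $\xi_m=\frac12$ a.e. on $\Sigma$, formula (2) gives
$$\log\Big|\frac{m(E+i\eta')}{m(E+i\eta)}\Big|\le C+\frac12\int_{\{y\notin\Sigma:\ \eta'<|y-E|<\eta\}}\frac{dy}{|y-E|}.$$
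Gaps shorter than $\eta^{10}$ contribute $O(1)$ by (7). By (S), at most $K$ other gaps meet the range of integration.

Take two of these, $\Gamma$ to the left of $E$ and $\Gamma'$ to the right. The numbers $s\in(0,\eta)$ with $E-s\in\Gamma$ and $E+s\in\Gamma'$ form an interval, possibly empty. Its length is at most $\min(1,|\Gamma|,|\Gamma'|)$, and its left endpoint is at least $\frac12\operatorname{dist}(\Gamma,\Gamma')$. By Lemma 11, its $ds/s$-measure is $O(\log\Lambda)$.

Outside these intervals, at most one of $E\pm s$ lies in one of the $K$ gaps. So the integral is at most $\log(\eta/\eta')+C\log\Lambda$, and
$$\omega(\eta')\le\Lambda^C(\eta'/\eta)^{1/2}\omega(\eta).$$
In particular $\omega(\eta^2)\le\eta^{2a}$, so the step can be repeated. Iterating it gives
$$\omega(\eta)\le C\eta^{1/2}e^{C(\log\log1/\eta)^2}$$
for all small $\eta$. ∎

Lemma 10 and Proposition 12 prove Theorem 2(a) for $\lambda<1$, and Aubry duality gives the case $\lambda>1$. Since $L=0$ on $\Sigma$ for $\lambda\le1$ [BJ, Corollary 2], hypotheses (H1)–(H4) hold with $d=\vartheta=1$. Proposition 4 proves Theorem 1(a).

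## 7. Trapping above the threshold

**Proposition 13.** Let $0\le\gamma=-\log\lambda<2\beta$ and $E_+=\max\Sigma$. Then
$$L(E_++i\eta)\ge(\log1/\eta)^{-C}$$
along a sequence $\eta\to0$.

*Proof.* Fix $\beta'\in(\gamma/2,\beta)$. Take convergents $p/q$ for which $\varepsilon=\alpha-p/q$ satisfies $|\varepsilon|\le e^{-\beta'q}$. In this proof $x\lesssim y$ means $|x|\le e^{o(q)}y$, uniformly in $\theta$.

*Step 1: the top periodic eigenvector.* Let $H^0(\theta)$ be the operator with frequency $p/q$ on $\ell^2(\mathbb Z/q\mathbb Z)$. Chambers' formula reads
$$\det(E-H^0(\theta))=\Delta(E)-2\lambda^q\cos2\pi q\theta,$$
where $\Delta$ is independent of $\theta$. The top eigenvalue $h(\theta)$ is simple. By continuity of the spectrum in the frequency, it lies within $o(1)$ of $\Sigma$. Its positive unit eigenvector has components $\varphi_j=\varphi(\theta+jp/q)$, with $\varphi$ analytic and 1-periodic. The eigenprojection is
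$$\Pi(\theta)=\operatorname{adj}(h-H^0(\theta))/\Delta'(h).$$

By [A2, Appendix A], the Lyapunov exponent at phase $\theta+iy$ is $\max(L(E),2\pi|y|-\gamma)$. It vanishes for $E\in\Sigma$ and $|y|\le\gamma/2\pi$. Unique ergodicity, compactness and submultiplicativity then give the following for each $\varepsilon'>0$. The $n$-step transfer matrices are $O(e^{\varepsilon'n})$ on this strip, uniformly for energies near $\Sigma$ and frequencies near $\alpha$.

Each entry of the adjugate is a sum of at most two determinants $P$, and these are transfer matrix entries. Hence the adjugate, and its derivatives of any fixed order in $E$ and $\theta$, are $\lesssim1$ when $|\operatorname{Im}\theta|\le\gamma/2\pi$ and $E\in h(\mathbb T)$.

For real $\theta$ we have $\varphi_{j+1}\le6\varphi_j$. Reduction of order gives
$$\operatorname{adj}(h-H^0)_{jj}=\varphi_j^2\sum_{i=j}^{j+q-1}\frac1{\varphi_i\varphi_{i+1}}\ge\frac16 .$$
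Since $\Delta'(h)$ is the trace of the adjugate, we get $\frac16\le\Delta'(h)\lesssim1$ and $1/\varphi\lesssim1$. Derivatives of $\varphi$ of any fixed order are $\lesssim1$, and $h'\lesssim\lambda^q$. Moreover, $h$ is an increasing function of $\cos2\pi q\theta$, with slope
$$2\lambda^q/\Delta'(h)\ge\lambda^qe^{-o(q)}.\tag{17}$$

*Step 2: the first-order correction.* Put $(Bv)_j=v_{j+1}-v_{j-1}$. Since $B$ is antisymmetric,
$$h_1:=\langle\varphi,B\varphi'\rangle=\operatorname{tr}(\Pi B\Pi').$$
In this trace, replace $\Pi$ by $\operatorname{adj}(h(0)-H^0(\theta))/\Delta'(h(0))$. This changes $h_1$ by $\lesssim\lambda^q$. The result is a $1/q$-periodic trigonometric polynomial of degree less than $2q$, and it is $\lesssim1$ on $|\operatorname{Im}\theta|\le\gamma/2\pi$. Its two nonconstant Fourier coefficients are therefore $\lesssim\lambda^q$. Thus
$$\max h_1-\min h_1\lesssim\lambda^q.\tag{18}$$

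Let $S$ be the constant Laurent coefficient of $(E-H^0)^{-1}$ at $E=h$:
$$S=\frac{\partial_E\operatorname{adj}}{\Delta'}-\frac{\Delta''\operatorname{adj}}{2\Delta'^2}.$$
It satisfies $(h-H^0)S=1-\Pi$. By covariance, the vector $SB\varphi'$ has components $\chi(\theta+jp/q)$ for a 1-periodic function $\chi$. We have $\chi,\chi'\lesssim1$ and
$$(h-H^0)\chi=B\varphi'-h_1\varphi.$$

Set $\psi=\varphi+\varepsilon\chi$, so that $e^{-o(q)}\le\psi\le2$. Taylor's formula gives
$$W(\theta):=\frac{\psi(\theta+\alpha)+\psi(\theta-\alpha)}{\psi(\theta)}+V(\theta)=h(\theta)+\varepsilon h_1(\theta)+O(\varepsilon^2e^{o(q)}).$$
Since $2\beta'>\gamma$, both $\varepsilon^2$ and $|\varepsilon|\lambda^q$ are exponentially smaller than $\lambda^q$. By (17) and (18), there are $W_0\in\mathbb R$ and $\tau=e^{-\gamma q-o(q)}$ such that
$$W\ge W_0+2\tau\ \text{ where }\cos2\pi q\theta\ge\tfrac12,\qquad W\le W_0\ \text{ where }\cos2\pi q\theta\le0 .$$

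*Step 3: wells and barriers.* Write $\psi_n=\psi(\theta+n\alpha)$ and $W_n=W(\theta+n\alpha)$. As a function of $n$, $\cos2\pi q(\theta+n\alpha)$ oscillates with period $M=1/(q|\varepsilon|)\ge e^{\beta'q}/q$. So the orbit passes alternately through *wells*, where $W_n\ge W_0+2\tau$, and *barriers*, where $W_n\le W_0$. There is one of each per period, and each has length at least $M/4$.

For real, finitely supported $v$,
$$\langle\psi v,H\psi v\rangle=\sum W_n\psi_n^2v_n^2-\sum\psi_n\psi_{n+1}(v_{n+1}-v_n)^2 .$$
Taking $v$ to be a tent function on a well gives
$$E_+\ge W_0+2\tau-M^{-2}e^{o(q)}\ge W_0+\tau.$$

On a barrier $[a,b]$, put $v_n=P(a,n;E_+)/\psi_n$ and $F_n=\psi_n\psi_{n+1}(v_{n+1}-v_n)$. Then $v_a=0$, $v_{a+1}\ge\frac12$, and
$$F_n-F_{n-1}=(E_+-W_n)\psi_n^2v_n,\qquad E_+-W_n\ge\tau.$$
So $v$ is increasing, and $v_{n+2s}\ge s^2\tau e^{-o(q)}v_n$. It therefore doubles every $e^{\gamma q/2+o(q)}$ steps. Consequently
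$$P(a,b;E_+)\ge e^{3\sigma M},\qquad\text{where }\ \sigma=e^{-\gamma q/2-o(q)}\ \text{ and }\ \sigma M\ge e^{cq}.$$

Put $\eta=e^{-\sigma M}$ and $z=E_++i\eta$, so that $|P(a,b;z)|\ge\eta^{-3}$. By (1),
$$|G(i,j;z)|\le\eta\,|G(b,j;z)|$$
whenever a barrier $[a,b]$ lies in $[i,j]$. Iterating over successive barriers gives $L(z)\ge M^{-1}\log(1/\eta)=\sigma$. Since $\log1/\eta\ge e^{cq}$, we have $\sigma\ge(\log1/\eta)^{-C}$. ∎

*Proof of Theorems 2(b) and 1(b).* For $\lambda\le1$ we have $L(E_+)=0$, so
$$L(E_++i\eta)=\int_0^\infty\nu([E_+-s,E_++s])\,\frac{\eta^2\,ds}{s(s^2+\eta^2)}.$$
A bound $\nu(I)\le C(\log1/|I|)^{-N}$ for short intervals, with $N>1$, would make the right side $O((\log1/\eta)^{1-N})$. If $e^{-2\beta}<\lambda\le1$, Proposition 13 rules this out for large $N$. With Aubry duality, this proves Theorem 2(b).

Now suppose $D(t)\le C(\log t)^{-N}$ for large $t$. For the spectral measure $\mu_\theta$ at site 0,
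$$\mu_\theta([E-s,E+s])\le Cs\int_0^{1/s}D(t)\,dt\le C(\log1/s)^{-N}.$$
The same bound then holds for $\nu$. For large $N$ this is impossible when $e^{-2\beta}<\lambda\le1$, as just shown.

If $\lambda>1$, the Lyapunov exponent is positive. Hence, for a.e. $\theta$, the measure $\mu_\theta$ is carried by a set of zero logarithmic capacity [S, §7]. The displayed bound with $N>1$ would give $\mu_\theta$ finite logarithmic energy, a contradiction. This proves Theorem 1(b). ∎
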